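\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\inv}{\imath}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\pH}{{}^{p}\!H}
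\newcommand{\Ch}{\operatorname{CC}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}

\title[The GV correspondence with an involution]{The Gopakumar-Vafa correspondence for Calabi-Yau threefolds with an involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bryan and Pietromonaco attach two kinds of Gopakumar-Vafa (GV) invariants to a Calabi-Yau threefold with a volume preserving involution, one built from stable pairs and one from perverse sheaves. They conjecture that the two agree, and verify this for local Abelian and Nikulin surfaces and a few other examples. We prove the conjecture for every quasi-projective Calabi-Yau threefold with such an involution, in every curve class for which it is formulated. The identity holds over each point of the Chow variety, whatever the singularities and multiplicities of the cycle. We also prove the conjectured symmetry of the equivariant Maulik-Toda polynomial and the expected finiteness of the invariants.

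We show that all of these invariants are obtained from those of the local quadric cone by taking vanishing cycles. We then smooth the cone and apply Zhao's theorem on local $\PP^1\times\PP^1$.
\end{abstract}

\maketitle

\section{Ordinary GV invariants, one cycle at a time}

In this paper a Calabi-Yau threefold (CY3) is a smooth complex quasi-projective threefold together with a nowhere vanishing algebraic $3$-form. Sheaf theory offers two candidates for its GV invariants. One comes from the stable pairs of Pandharipande and Thomas (PT) \cite{PT}, and the other from the perverse sheaves of Maulik and Toda (MT) \cite{MT}. Bryan and Pietromonaco \cite{BP} adapted both to a CY3 with an involution, and our aim is to prove that their two definitions agree. We work over one point of the Chow variety at a time, so we first recall the ordinary theory in that form.

\subsection{The PT and MT functions}
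Let $\gamma$ be a compact effective $1$-cycle on a CY3 $Y$. Let $\PT_n(Y)_\gamma$ be the locus of stable pairs $(F,s)$ with cycle $\gamma$ and $\chi(F)=n$. We set
\[
Z^{\PT}(\gamma)=\sum_n e\big(\PT_n(Y)_\gamma,\nu\big)\,y^n,
\]
where the Euler characteristic is weighted by the Behrend function $\nu$ \cite{Behrend} of the whole moduli space of pairs.

Let $\pi$ be the Hilbert-Chow morphism of the moduli space of stable one dimensional sheaves with $\chi=1$. This space has a canonical d-critical structure \cite{BBBBJ}. An orientation, that is, a square root of the virtual canonical bundle, then determines a perverse sheaf $\phi^\bullet$ \cite[Thm.~6.9]{BBDJS}. Following \cite{MT}, the orientation is required to be \emph{Calabi-Yau}: the square root is a trivial line bundle near each fiber of $\pi$. Taking stalks at $\gamma$, we set
\[
\MT(\gamma)=\sum_i\chi\big(\pH^i(R\pi_*\phi^\bullet)_\gamma\big)\,y^i .
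\]

Write $\psi_x=2+x+x^{-1}$. Let $\alpha$ be a function on the non-zero elements of a free commutative monoid, with values in $\QQ[y^{\pm1},w^{\pm1/2}]$. We define a function $\E(\alpha)$ on the monoid by
\begin{equation}\label{eqn: E}
\sum_\gamma \E(\alpha)(\gamma)\,Q^\gamma=
\exp\bigg(\sum_{k>0}\sum_{\gamma\neq0}\frac{Q^{k\gamma}}{k}\cdot
\frac{\alpha(\gamma)\big(-(-y)^k,w^k\big)}{\psi_{-(-y)^k}}\bigg),
\end{equation}
expanded as a Laurent series in $y$. The local form of the Maulik-Toda conjecture \cite[Conj.~3.14]{MT} reads $Z^{\PT}=\E(\MT)$.

\subsection{The local quadric: Zhao's theorem}
On $Y=\Tot(K_{\PP^1\times\PP^1})$, the compact effective $1$-cycles are the effective divisors of the zero section. The MT moduli spaces are the smooth moduli spaces of stable sheaves on the surface, and $\phi^\bullet$ is the shifted constant sheaf. The following result, from a recent preprint, is the one enumerative input to our argument.

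\begin{theorem}[Zhao \cite{Zhao}]\label{thm: Zhao}
For $Y=\Tot(K_{\PP^1\times\PP^1})$, the identity $Z^{\PT}=\E(\MT)$ holds at every effective divisor of $\PP^1\times\PP^1$.
\end{theorem}

\section{The correspondence for CY3s with an involution}

Let $(X,\Omega)$ be a CY3 and let $\inv$ be a non-trivial involution with $\inv^*\Omega=\Omega$. Its fixed locus is a smooth curve, possibly empty. We call a compact effective $1$-cycle \emph{admissible} if it is invariant and none of its components is pointwise fixed. We call $\beta\in H_2(X)$ admissible if no effective cycle in that class has a pointwise fixed component. These are the classes considered in \cite[Assumption~2.1]{BP}.

\subsection{$\inv$-PT theory}
Let $R_+$ and $R_-$ be the trivial and sign representations, and let $R_{\reg}=R_+\oplus R_-$. An equivariant sheaf $F$ with compact support has two integer invariants $n,\epsilon$, given by
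\[
\chi(F)=nR_{\reg}+\epsilon R_- .
\]
Let $\PT_{n,\epsilon}(X,\inv)$ be the moduli space of equivariant stable pairs with these invariants. For an admissible cycle $\gamma$ we set
\[
Z^{\PT}_\inv(\gamma)=\sum_{n,\epsilon}e\big(\PT_{n,\epsilon}(X,\inv)_\gamma,\nu\big)\,y^nw^\epsilon .
\]
Integrating over the cycles of class $\beta$ with respect to Euler characteristic gives the coefficient of $Q^\beta$ in the partition function $Z^{\PT}(X,\inv)$ of \cite{BP}. The first kind of invariant is defined by
\begin{equation}\label{eqn: nPT}
\log Z^{\PT}(X,\inv)=\sum_{k>0}\sum_{\beta,g,h}\frac{Q^{k\beta}}{k}\,
n^{\PT}_{g,h}(\beta)\,\psi_{-(-y)^k}^{h-1}\,\psi_{w^k}^{g+1-2h}.
\end{equation}

\subsection{$\inv$-MT theory}
A pure one dimensional equivariant sheaf $F$ with $n(F)=1$ is \emph{$\inv$-stable} if $n(F')\leq0$ for every equivariant subsheaf $F'$ with $\dim F/F'=1$. This agrees with \cite[Defn.~2.6]{BP}, because the condition imposed there when $\dim F/F'=0$ is automatic. Let $\M^\epsilon$ be the moduli space of $\inv$-stable sheaves with invariant $\epsilon$, and let $\pi^\epsilon$ be its Hilbert-Chow morphism, which is proper \cite[Remark~2.7]{BP}. Using a Calabi-Yau orientation near the fiber over $\gamma$, we set
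\[
\MT_\inv(\gamma)=\sum_{i,\epsilon}\chi\big(\pH^i(R\pi^\epsilon_*\phi^\bullet)_\gamma\big)\,y^iw^\epsilon .
\]
Let $\MT_\beta(y,w)$ be the Euler characteristic integral of $\MT_\inv$ over the invariant cycles of class $\beta$. Given a global Calabi-Yau orientation, as is assumed in \cite{BP}, this is the polynomial defined there. The second kind of invariant is defined by
\begin{equation}\label{eqn: nMT}
\MT_\beta(y,w)=\sum_{g,h}n^{\MT}_{g,h}(\beta)\,\psi_y^h\,\psi_w^{g+1-2h}.
\end{equation}
This presupposes that $\MT_\beta$ is a Laurent polynomial invariant under $w\leftrightarrow w^{-1}$, which is itself a conjecture in \cite{BP}.

\subsection{Results}
Our main theorem is \cite[Conj.~2.9]{BP} in full, together with the conjectural symmetry just mentioned and the finiteness predicted in \cite[Remark~2.5]{BP}.

\begin{theorem}\label{thm: global}
Let $X$ be any CY3 with a volume preserving involution, and let $\beta$ be an admissible class. Then $\MT_\beta(y,w)$ is a Laurent polynomial invariant under $w\leftrightarrow w^{-1}$, and for all $g$ and $h$
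\[
n^{\PT}_{g,h}(\beta)=n^{\MT}_{g,h}(\beta).
\]
These numbers are integers. They vanish for all but finitely many $(g,h)$, and they vanish unless $h\geq0$ and $g\geq2h-1$.
\end{theorem}

We deduce it from a statement about individual cycles.

\begin{theorem}\label{thm: local}
A Calabi-Yau orientation exists on an analytic neighborhood of the fiber of $\pi^\epsilon$ over any admissible cycle $\gamma$. The series $\MT_\inv(\gamma)$ does not depend on its choice, and is a Laurent polynomial invariant under $w\leftrightarrow w^{-1}$. On the monoid of admissible cycles,
\[
Z^{\PT}_\inv=\E(\MT_\inv).
\]
\end{theorem}

\begin{remark}
Bryan and Pietromonaco prove the equality of invariants for $S\times\CC$ with $S$ an Abelian or Nikulin surface \cite[Thm.~2.13]{BP}. They also treat a rigid smooth curve in degree one, the fiber class of certain elliptic fibrations, and the local football. Their sequel \cite{BP2} extends the PT definition, with integrality and finiteness, to local orbifold curves and surfaces of type $A_N$. Theorem~\ref{thm: global} applies equally to compact threefolds, and to all multiples of a local curve of any genus, the case raised in \cite[Remark~3.3]{BP}. Cycles with a pointwise fixed component lie outside the conjecture, and we say nothing about them.
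\end{remark}

\subsection{Method}
In Section~\ref{sec: cone} we describe sheaves on the quadric cone $\PP(1,1,2)$ and on its smoothing $\PP^1\times\PP^1$ by one family of Higgs bundles. In Section~\ref{sec: model} we show that, near any admissible cycle, $[X/\inv]$ is an open subset of a torsor under the canonical bundle of an open piece of the cone. The torsor defines a function on the Hitchin base. In Sections~\ref{sec: MT} and \ref{sec: PT} we show that the vanishing cycles of this function carry the MT and PT functions of the local cone to those of $(X,\inv)$. We also show that the functions of the cone are specializations of those of the smooth quadric. Section~\ref{sec: proof} assembles the proof.

Several ideas come from earlier work. Applying vanishing cycles on the base to a known identity is the method of Maulik and Toda for irreducible cycles on local surfaces \cite{MT}, and of Maulik-Shen \cite{MS} and Kinjo-Koseki \cite{KK} for Higgs bundles. Torsors under a canonical bundle were related to critical loci by Kinjo and Masuda \cite{KM}. Our description of stable pairs is a twisted form of Diaconescu's ADHM sheaves \cite{Diaconescu}. Smoothing a Kleinian point by turning on a residue is the Higgs bundle form of the deformation in \cite{CBH}. The use of Lagrangian cycles builds on \cite{Behrend}.

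\section{Motivating example: the local quadric cone}\label{sec: cone}

\subsection{Higgs pairs on the teardrop}
Let $u,v,z$ be the coordinates of weights $1,1,2$ on the stack $\PP(1,1,2)$, and let $\cS$ be the complement of $[0:1:0]$. Forgetting $v$ maps $\cS$ to the teardrop $\cP=\PP(1,2)$. The coarse space of $\cP$ is $\PP^1$ with coordinate $x=u^2/z$, and its only stacky point is $D=\{u=0\}$. Put
\[
\cL=\OO_{\cP}(2)(-D),\qquad \cK=K_{\cP}\otimes\cL^{-1}\cong\OO_{\cP}(-4).
\]
Then $\cS=\Tot(\cL)$ with tautological section $uv$, and $K_{\cS}$ is the pullback of $\cK$. Where $x\neq\infty$ we trivialize $\OO(2)$ by $z$ and put $\lambda=uv/z$. Where $x\neq0,\infty$ we trivialize $K_{\cP}$ by $dx$ and $\cK$ by $d\lambda\wedge dx$.

\begin{definition}
A \emph{Higgs pair with residue $t\in\CC$} is a vector bundle $\cE$ on $\cP$ with a map $A:\cE\to\cE(2)$ such that $A|_D$ acts by $\pm t$ on the $R_\pm$-isotypic part $\cE_\pm$ of $\cE|_D$. We write
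\[
r_\pm=\dim\cE_\pm,\quad \rr=(r_+,r_-),\quad r=r_++r_-,\quad n=\chi(\cE),\quad \epsilon=\tfrac12(r_--r_+).
\]
A pair with $n=1$ is \emph{stable} if every proper $A$-invariant subbundle has $\chi\leq0$.
\end{definition}

Pushing forward to $\PP^1$ identifies a Higgs pair with a triple $(E,A,E_-)$. Here $E$ is a bundle on $\PP^1$ with $\chi(E)=n$, $A:E\to E(1)$ is a map, and $E_-\subset E|_0$ is a subspace of dimension $r_-$. The map $A(0)$ acts by $-t$ on $E_-$ and by $t$ on $E|_0/E_-$. Stability is the usual slope stability of $(E,A)$.

Let $B_r$ be the affine space of polynomials $\lambda^r+\sum_{i=1}^r b_i(x)\lambda^{r-i}$ with $\deg b_i\leq i$. The union $B=\bigsqcup_rB_r$ is a free commutative monoid under multiplication. On every moduli space below, $\rho$ denotes the map which takes the characteristic polynomial of $A$.

If $t=0$ then $A$ is a map $\cE\to\cE\otimes\cL$. So Higgs pairs with residue $0$ are the same as pure one dimensional sheaves on $\cS$ with compact support.

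\subsection{Lifts to a threefold}
Fix a circle $\Sigma$ centered at $x=0$. It cuts $\cP$ into closed discs $\Delta_0$ and $\Delta_\infty$. Let $W(x,\lambda)$ be holomorphic on an open subset of $\CC^*\times\CC$, and write $W_\lambda=\partial W/\partial\lambda$. On the open set of $b\in B$ whose roots $\lambda_i(x)$ over $\Sigma$ lie in the domain of $W$, we define the holomorphic function
\[
f_W(b)=\frac1{2\pi i}\oint_\Sigma\sum_iW(x,\lambda_i(x))\,dx .
\]
It satisfies $f_W(bb')=f_W(b)+f_W(b')$.

\begin{definition}
A \emph{$W$-lift} of a Higgs pair consists of holomorphic sections $\Theta_0,\Theta_\infty$ of $\cEnd(\cE)\otimes\cK$ near $\Delta_0,\Delta_\infty$ which commute with $A$ and satisfy
\begin{equation}\label{eqn: glue}
\Theta_\infty-\Theta_0=W_\lambda(x,A)\quad\text{near }\Sigma .
\end{equation}
The right side is defined by the holomorphic functional calculus. A \emph{framing} of a lift is a section $s\in H^0(\cE)$ which generates $\cE$ under $A$ and $\Theta_0$ at a general point.
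\end{definition}

For $t=0$, a $W$-lift is a sheaf on the $K_{\cS}$-torsor $\cT_W$ obtained by gluing the trivial torsors over the two discs by the translation $W_\lambda\,d\lambda\wedge dx$. A framed lift is a stable pair on $\cT_W$. The torsor is defined near the curve in question, and it inherits the canonical volume form of $\Tot(K_{\cS})$.

Let $P_t(\rr,n)$ be the moduli space of framed $0$-lifts of Higgs pairs with residue $t$. Let $N_t(\rr)$ be the moduli space of stable Higgs pairs with residue $t$. We will see that both are proper over $B_r$ and that $N_t(\rr)$ is smooth (Lemmas~\ref{lem: N} and \ref{lem: proper}). We define functions on $B$ by
\begin{align*}
Z_t(b)&=\sum_{\rr,n}e\big(P_t(\rr,n)_b,\nu\big)\,y^nw^\epsilon,\\
M_t(b)&=\sum_{\rr,i}\chi\Big(\pH^i\big(R\rho_*\QQ_{N_t(\rr)}[\dim N_t(\rr)]\big)_b\Big)\,y^iw^\epsilon .
\end{align*}
Thus $Z_0$ and $M_0$ are the PT and MT functions of the local cone $\Tot(K_{\cS})$.

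For example, take $b=\lambda-cx$, which corresponds to the line $v=cu$ through the vertex. For each of $\rr=(1,0)$ and $\rr=(0,1)$ we have $N_0=\CC$ and $P_0=\CC\times\PP^{n-1}$. Hence
\[
M_0(b)=-(w^{1/2}+w^{-1/2}),\qquad Z_0(b)=M_0(b)\,\psi_y^{-1}.
\]
The two terms of $M_0(b)$ come from the two rulings of the smooth quadric, as we now explain.

\subsection{Smoothing the cone}

\begin{proposition}\label{prop: smooth quadric}
For $t\neq0$ we have $Z_t=\E(M_t)$ and $M_t(y,w)=M_{-t}(y,w^{-1})$.
\end{proposition}

\begin{proof}
When $t\neq0$, the subspace $E_-$ is the $(-t)$-eigenspace of $A(0)$. So a Higgs pair is just a pair $(E,A)$ with $A(0)^2=t^2$, and $r_\pm$ is the multiplicity of the eigenvalue $\pm t$. This gives the second identity.

Use homogeneous coordinates $[x:z:\lambda:x']$ on $\PP^3$, and let $S_t$ be the complement of $o=[0:0:0:1]$ in the smooth quadric $xx'=\lambda^2-t^2z^2$. The map $[x:z]:S_t\to\PP^1$ is affine. A pure one dimensional sheaf on $S_t$ with compact support is a bundle $E$ with commuting maps $A,A':E\to E(1)$ such that $xA'=A^2-t^2z^2$. The map $A'$ exists exactly when $A(0)^2=t^2$, and it is then unique. So these sheaves are the Higgs pairs with residue $t$, also in families. The fiber $x=0$ consists of one line from each ruling, so $\rr$ is the bidegree of the support.

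The canonical bundle of $S_t$ is pulled back from $\OO_{\PP^1}(-2)$. A map $E\to E(-2)$ which commutes with $A$ also commutes with $A'$ and preserves $E_-$. So $0$-lifts are sheaves on $\Tot(K_{S_t})$. It follows that $P_t$ and $N_t$ are the PT and MT spaces of local $\PP^1\times\PP^1$, restricted to the open set of divisors which miss $o$.

In bidegree $\rr$, projection from $o$ identifies this open set with the closed affine subspace of $B_r$ of polynomials having multiplicity at least $r_\pm$ at $(0,\pm t)$. The identification takes sums to products, and $\epsilon$ is additive. The first identity now follows from Theorem~\ref{thm: Zhao}.
\end{proof}

\subsection{Two operations on constructible functions}
Let $\alpha$ be a constructible function and $f$ a holomorphic function. Define $(\Phi_f\alpha)(b)$ to be $\alpha(b)$ minus the Euler integral of $\alpha$ over the Milnor fiber of $f-f(b)$ at $b$. Let $\alpha_t$, $t\in\CC^*$, be a family of functions which is algebraically constructible in $(b,t)$. Define $(\Psi\alpha_t)(b)$ to be the Euler integral of $\alpha_t$ over the ball of radius $\delta$ about $b$, for $0<|t|\ll\delta\ll1$.

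These operations are induced on stalk Euler characteristics by the vanishing and nearby cycle functors, which are perverse exact when suitably shifted. Both operations commute with proper pushforward. The operation $\Psi$ commutes with exterior products, and the Thom-Sebastiani theorem \cite{Massey} gives $\Phi_{f\boxplus f'}(\alpha\boxtimes\alpha')=\Phi_f\alpha\boxtimes\Phi_{f'}\alpha'$. We apply both to series one coefficient at a time.

\begin{lemma}\label{lem: commute}
The operations $\Phi_{f_W}$ and $\Psi$ commute with $\E$ on constructible functions on $B$.
\end{lemma}

\begin{proof}
On $B_r$, each coefficient of $\E(\alpha)$ is a finite linear combination of functions built from the coefficients of $\alpha$ by exterior products and by pushforward along the maps $(b,b')\mapsto bb'$ and $b\mapsto b^k$. These maps are finite. They pull $f_W$ back to $f_W\boxplus f_W$ and $kf_W$, and $\Phi_{kf}=\Phi_f$.
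\end{proof}

\section{A local model near an invariant curve}\label{sec: model}

\subsection{Overview}
We now fix an admissible cycle $\gamma\neq0$ with reduced support $C$, and we put $\cX=[X/\inv]$ and $\cC=[C/\inv]$. We first show that sheaves on $\cX$ near $\cC$ are $W$-lifts for a suitable $W$. We then describe $W$-lifts as critical points.

\subsection{Embedding in a torsor}
Let $H$ be the pullback of an ample line bundle on $X/\inv$. After passing to a power, $H$ and $H^2$ have finite dimensional invariant spaces of sections which separate $1$-jets at any four points. This choice does not depend on $\gamma$.

\begin{lemma}\label{lem: projection}
There is a smooth morphism $p$ from a Zariski neighborhood of $\cC$ to $\cS$ which induces isomorphisms on stabilizers along $\cC$ and is injective on $\cC$ outside a finite set.
\end{lemma}

\begin{proof}
Take general anti-invariant sections $u,v$ of $H$ and a general invariant section $z$ of $H^2$. On $\cX$ these are sections of $H\otimes R_-$ and of its square. Put $p=[u:v:z]$.

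The curve $C$ contains finitely many fixed points. At each of them $z\neq0$ and $du,dv$ span the anti-invariant cotangent space. So $p$ is locally the projection $[\CC^2/\pm1]\times\CC\to[\CC^2/\pm1]$.

At one or two non-fixed points in distinct orbits, the $1$-jets of $u,v,z$ are arbitrary. Each of the conditions $u=z=0$, $u=v=0$ and $\operatorname{rank}dp<2$ has codimension two, so none of them occurs at a non-fixed point of $C$. Equality of the images of two such points also has codimension two, so it occurs for only finitely many pairs of orbits.
\end{proof}

Since $\cS\to\cP$ is affine, $\cC\to\cP$ is finite. Each component $\cC_i$ of $\cC$ maps birationally to a plane curve $b_i(x,\lambda)=0$, and the $b_i\in B$ are distinct and irreducible. An invariant effective cycle $\gamma'\leq\gamma$ is a sum $\sum m_i\cC_i$, and we put $b_{\gamma'}=\prod b_i^{m_i}$. This identifies such cycles with the divisors of $b_\gamma$ in $B$.

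\begin{proposition}\label{prop: model}
For suitable $p$, $\Sigma$ and $W$, an analytic neighborhood of $\cC$ has an open embedding into $\cT_W$ which commutes with the maps to $\cS$ and preserves volume forms.

For every $\gamma'\leq\gamma$, this identifies pure sheaves on $\cX$ with cycle $\gamma'$ with $W$-lifts of Higgs pairs with residue $0$ and characteristic polynomial $b_{\gamma'}$. It also identifies their deformations. The invariants $n$ and $\epsilon$ are preserved, and $r=H\cdot\gamma'$.
\end{proposition}

\begin{proof}
Call a local holomorphic section $\theta$ of $p^*K_{\cS}\subset\Omega^2_{\cX}$ a \emph{primitive} if $d\theta=\Omega$. Primitives exist locally: integrate along the fibers of $p$, and average over $\inv$ at a fixed point. Two germs of primitives differ by the pullback of a $2$-form on $\cS$. A primitive defines a volume preserving local isomorphism from $\cX$ to $\Tot(K_{\cS})$.

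Replace $z$ by $z-cu^2$ for a general $c$. Then $\cC\to\cP$ is \'etale over $\infty$, and $p$ is injective on that fiber. Choose $\Sigma$ so large that the same holds over $\Delta_\infty$, and that a primitive $\theta_\infty$ exists near the part of $\cC$ over $\Delta_\infty$.

Finitely many points $q\in p(\cC)$ have more than one preimage in $\cC$. At these preimages, choose germs of primitives whose values in $K_{\cS}|_q$ are pairwise distinct. This is possible at the stacky point too, because its stabilizer acts trivially on $K_{\cS}$. Consider the primitives near $\cC$ which, over each such $q$, differ from the chosen germs by the pullback of one common germ. On $p(\cC)$ they form a torsor under the sheaf of germs of sections of $K_{\cS}$. The part of $p(\cC)$ over $\Delta_0$ is the quotient by $\pm1$ of the compact set cut out by $|u|\leq\text{const}$ on an affine plane curve. This set has a basis of invariant Stein neighborhoods. By Cartan's Theorem B, the torsor has a section $\theta_0$ over $\Delta_0$.

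Over $\Sigma$, the curve $p(\cC)$ is a disjoint union of graphs $\lambda=\lambda_i(x)$. Near them $\theta_\infty-\theta_0=a\,d\lambda\wedge dx$ for a holomorphic function $a$. Near the $i$th graph put $W=\int_{\lambda_i(x)}^\lambda a\,d\lambda$. The two primitives now define a local isomorphism to $\cT_W$. It is injective on the compact set $\cC$, so it is an open embedding near $\cC$.

We claim that any compact irreducible curve in $\cT_W$ lying over $p(\cC_i)$ equals $\cC_i$. Since $p$ is birational on $\cC_i$, the normalization of such a curve also maps to $\cC_i$ over $\cS$. Its two maps to $\cT_W$ differ by a section of the pullback of $\cK$. This bundle has negative degree, so the section is zero, which proves the claim. Hence every $W$-lift over $b_{\gamma'}$ is supported on $\cC$ and has cycle $\gamma'$. By GAGA, this gives the identification of sheaves and of their deformations.

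The bundle $\cE$ is the pushforward of the sheaf $F$, so $\chi(\cE)=n(F)$. Its rank is the degree of $H^2$ on $\gamma'/\inv$, which is $H\cdot\gamma'$. Since $p^*\OO(1)=H\otimes R_-$, we have $\chi(\cE(1))=n+\epsilon(F)+r/2$. The sequence $0\to\cE\to\cE(1)\to\cE(1)|_D\to0$ gives $\chi(\cE(1))=n+r_-$. Thus $\epsilon(F)=(r_--r_+)/2$.
\end{proof}

\subsection{Lifts as critical points}\label{subsec: critical}
Fix $\rr$, $n$, and a finite type open substack $\mathfrak B$ of the smooth stack of bundles on $\cP$ with these invariants. Choose $k$ such that for all $\cE\in\mathfrak B$
\begin{equation}\label{eqn: vanishing}
H^1\big(\cEnd(\cE)\otimes\cL(k\infty)\big)=H^1\big(\cE(k\infty)\big)=0 .
\end{equation}
Let $U$ be the stack of tuples $(t,\cE,A,s,\bar\Theta,\bar\jmath)$, where
\begin{itemize}
\item $\cE\in\mathfrak B$ and $s\in H^0(\cE(k\infty))$;
\item $A:\cE\to\cE(2)(k\infty)$ acts by $\pm t$ on $\cE_\pm$;
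\item $\bar\Theta$ and $\bar\jmath$ are sections of $\cEnd(\cE)\otimes\cK$ and $\cE^\vee\otimes K_{\cP}$ over the divisor $k\infty$.
\end{itemize}
By \eqref{eqn: vanishing}, $U$ is smooth over the $t$-line. The characteristic polynomial gives a map $\rho:U\to B'$, where $B'\supset B_r$ is defined by the bounds $\deg b_i\leq(k+1)i$. Extend $\bar\Theta$ and $\bar\jmath$ holomorphically over $\Delta_\infty$ in any way, and put
\[
G=\frac1{2\pi i}\oint_\Sigma\big(\tr(\bar\Theta A)+\bar\jmath s\big).
\]
This is a residue at $\infty$, so it is a well defined regular function on $U$.

\begin{lemma}\label{lem: critical}
For any $W$, the critical locus of $G-f_W\rho$ along the fibers of $t$ parameterizes the following data: a Higgs pair with $\cE\in\mathfrak B$, sections $s\in H^0(\cE)$ and $j\in H^0(\cE^\vee\otimes K_{\cP})$, and sections $\Theta_0,\Theta_\infty$ satisfying \eqref{eqn: glue} and
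\[
[A,\Theta_0]+sj=0 .
\]
The open substack where $s$ generically generates $\cE$ under $A$ and $\Theta_0$ is the space of framed $W$-lifts. If $s$ and $\bar\jmath$ are omitted from $U$, the critical locus is the stack of $W$-lifts.
\end{lemma}

\begin{proof}
We compute at a point with values in an Artinian ring. All the cohomology groups below commute with base change by \eqref{eqn: vanishing}. The derivatives in $\bar\Theta$ and $\bar\jmath$ vanish exactly when $A$ and $s$ have no pole at $\infty$.

The derivative along $\delta A\in H^0(\cEnd(\cE)\otimes\cL(k\infty))$ is
\[
\frac1{2\pi i}\oint_\Sigma\tr\big((\bar\Theta-W_\lambda(x,A))\,\delta A\big).
\]
This is the Serre pairing of $\delta A$ with a \v Cech class in $H^1(\cEnd(\cE)\otimes\cK(-k\infty))$. So it vanishes for all $\delta A$ exactly when \eqref{eqn: glue} has a solution with $\Theta_\infty|_{k\infty}=\bar\Theta$. The solution is unique, since the corresponding $H^0$ is dual to the first group in \eqref{eqn: vanishing}. In the same way, the derivative in $s$ vanishes exactly when $\bar\jmath$ extends to a global section $j$, which is unique.

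Every first order deformation of $\cE$ comes from regluing at a fixed non-stacky interior point $q\in\Delta_0$, by an endomorphism $\kappa$ with a pole at $q$. Keep $\bar\Theta$ and $\bar\jmath$ fixed, and choose $\delta A$ and $\delta s$ with the required polar parts $[\kappa,A]$ and $\kappa s$ at $q$. Given the previous equations, the derivative is
\[
\frac1{2\pi i}\oint_\Sigma\big(\tr(\Theta_0\,\delta A)+j\,\delta s\big)=\operatorname{Res}_q\tr\big(\kappa([A,\Theta_0]+sj)\big).
\]
Its vanishing for all $\kappa$ is the stated equation. The computation without $s$ and $\bar\jmath$ is the same.

Finally, the scheme of matrices satisfying $[A,\Theta]+sj=0$ with $s$ a cyclic vector is smooth, and $j=0$ on it \cite[Ch.~2]{Nakajima}. So in a family where $s$ generates generically, $j$ vanishes on a fiberwise dense open set, and hence everywhere.
\end{proof}

The proof allows $W$ to depend on parameters. If $W\in\CC[x^{\pm1},\lambda]$, it is algebraic over any base, with the charts $x\neq\infty$ and $x\neq0$ in place of the discs.

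\section{Reduction to the cone (MT theory)}\label{sec: MT}

\subsection{Overview}
From now on $W$ is the function of Proposition~\ref{prop: model} and $f=f_W$. The result of this section is the following.

\begin{proposition}\label{prop: MT}
We have $M_0=\Psi M_t$. For $0\neq\gamma'\leq\gamma$, a Calabi-Yau orientation exists near the fiber of $\pi^\epsilon$ over $\gamma'$, and for any such orientation
\[
\MT_\inv(\gamma')=(\Phi_fM_0)(b_{\gamma'}).
\]
\end{proposition}

We first identify $\M^\epsilon$, near the whole fiber, with the critical locus of $f\rho$ on $N_0$. We then check that this chart induces the canonical d-critical structure.

\subsection{A critical chart along the fiber}
Fix $\rr$, and let $N\to\CC$ be the moduli space with fibers $N_t=N_t(\rr)$.

\begin{lemma}\label{lem: N}
The space $N$ is smooth over $\CC$ and proper over $B_r\times\CC$, and $K_{N_0}$ is trivial. If $r=H\cdot\gamma'$ and $\epsilon=(r_--r_+)/2$, then pushforward along $p$ identifies the germ of $\M^\epsilon$ along the fiber over $\gamma'$ with the germ of $\Crit(f\rho|_{N_0})$ along the fiber over $b_{\gamma'}$.
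\end{lemma}

\begin{proof}
Stable pairs $(E,A)$ on $\PP^1$ with $\chi=1$ have a fine moduli space which is proper over $B_r$ \cite{Nitsure}. The space $N$ is closed in the product of $\CC$ with a Grassmann bundle over it. This proves properness.

Omit $s$ and $\bar\jmath$ from $U$. Higgs pairs are the zeros of a section of a vector bundle on a smooth stack, namely the polar part of $A$. The function $G$ pairs this section with the Lagrange multiplier $\bar\Theta$. Apply Lemma~\ref{lem: critical} to the zero function in place of $W$. It shows that the cokernel of the fiberwise derivative of the section is dual to the space of $0$-lifts. A $0$-lift gives a map of Higgs bundles $E\to E(-2)$, which is zero if the pair is stable. So the section is transverse along the stable locus, and $N$ is smooth over $\CC$. Transversality also lets us eliminate the multiplier. Thus for any function $W'$,
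\begin{equation}\label{eqn: crit N}
\Crit(f_{W'}\rho|_{N_0})\ \text{ is the moduli space of $W'$-lifts of stable Higgs pairs.}
\end{equation}

Since $\cL\cong\OO(D)$, the class of the tangent bundle of $N_0$ is
\[
R\Gamma(\cEnd(\cE)\otimes\cL)-R\Gamma(\cEnd(\cE))+\OO=\Hom(\cE_+,\cE_-)+\Hom(\cE_-,\cE_+)+\OO .
\]
Its determinant is trivial, and its rank is $2r_+r_-+1$.

By Proposition~\ref{prop: model} and \eqref{eqn: crit N}, it remains to compare the two notions of stability. Saturated subsheaves of $F$ correspond to subbundles of $E$ invariant under $A$ and the $\Theta_i$. So $F$ is $\inv$-stable if $(E,A)$ is stable. Suppose $(E,A)$ is not stable, and let $E'$ be its maximal destabilizing Higgs subbundle, so that $\chi(E')\geq1$. The operator $W_\lambda(x,A)$ preserves $E'$. Hence the $\Theta_i$ glue to a map of Higgs bundles $E'\to(E/E')(-2)$, which vanishes by comparison of slopes. Thus $E'$ is invariant under the $\Theta_i$, and $F$ is not $\inv$-stable.
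\end{proof}

\subsection{The d-critical structure}
Let $I\subset\OO_{N_0}$ be the Jacobian ideal of $f\rho$. Near the fiber, the canonical d-critical structure of $\M^\epsilon$ is a section $\sigma$ of $\OO_{N_0}/I^2$, taken modulo locally constant functions. Since the torsor $\cT_W$ is only analytic, we compute $\sigma$ by algebraic approximation.

We recall how $\sigma$ is evaluated on an Artinian subscheme $\Spec R\subset\M^\epsilon$ with ideal $J\subset\OO_{N_0}$. The volume form is a negative cyclic class $[\Omega]\in HC^-_3(\cX)=H^0(K_{\cX})$. The family $F$ over $R$ defines a functor
\[
R\Gamma(-\otimes F):\operatorname{Perf}(\cX)\to\operatorname{Perf}(R).
\]
The shifted symplectic form restricts to the weight two part of the image of $[\Omega]$ in $HC^-_3(R)$ \cite[\S5]{BD}. That part of $HC^-_3(R)$ is
\[
H^1(F^2\mathrm{dR}_R)=\ker\big(d:\OO_{N_0}/J^2\to\Omega^1_{N_0}/J\Omega^1_{N_0}\big)/\CC ,
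\]
and the element so obtained is $\sigma$ modulo $J^2$ (see \cite[Thm.~3.18]{BBBBJ} and \cite{KPS}).

\begin{lemma}\label{lem: dcritical}
Near the fiber over $\gamma'$ we have $\sigma=c\,f\rho$, where $c$ is a universal non-zero constant.
\end{lemma}

\begin{proof}
\emph{Step 1: algebraic torsors.} We first prove the same formula for the threefold $\cT_{W'}$, where $W'\in\CC[x^{\pm1},\lambda]$. Let $\widehat S$ be the minimal resolution of the coarse space of $\cS$. The torsor $\cT_{W'}$ is pulled back from the coarse space, and we let $\widehat T$ be its pullback to $\widehat S$. This is the $K_{\widehat S}$-torsor with class $d\eta$, where
\[
\eta=[W'dx]\in H^1(\widehat S,\Omega^1)\subset HH_0(\widehat S).
\]
We use the following consequence of \cite[Thm.~1.1]{KM} and \cite[Cor.~6.19]{BCS}, valid for any smooth quasi-projective surface and any such $\eta$. As a $(-1)$-shifted symplectic stack, the stack of compactly supported perfect complexes on $\widehat T$ is the derived critical locus of the function defined by $\eta$ on the corresponding stack for $\widehat S$. By Riemann-Roch, the value of this function at a complex is, up to sign, the integral of $\eta$ over its support cycle.

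The McKay equivalence $\operatorname{Perf}(\cS)\simeq\operatorname{Perf}(\widehat S)$ \cite{BKR} is linear over the coarse space. By flat base change it gives an equivalence between $\operatorname{Perf}(\cT_{W'})$ and $\operatorname{Perf}(\widehat T)$ which commutes with pushforward to the surfaces. This equivalence is the identity on a dense open set, so it matches the volume forms. The class $\eta$ is trivial on the exceptional curve, which lies over $x=0$. Its integral over the rest of the support is the contour integral $f_{W'}\rho$. The derived moduli stack of $\cS$ is smooth at a stable sheaf $F$, since $\Hom(F,F\otimes K_{\cS})=0$. So the canonical d-critical structure for $\cT_{W'}$ is $c\,f_{W'}\rho$, with $c$ depending only on conventions.

\emph{Step 2: dependence on a finite neighborhood.} Fix a point of the fiber, with maximal ideal $\mathfrak m$, and an integer $l$. Put $J=I+\mathfrak m^l$ and $R=\OO_{N_0}/J$. By Krull's intersection theorem it suffices to prove the lemma modulo $J^2$.

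Let $\cC_e$ be the $e$th infinitesimal neighborhood of $\cC$ in $\cX$. For large $e$, the family over $R$ is supported on $\cC_e$, so its functor factors through $\operatorname{Perf}(\cC_e)$. Let $\mathcal H_j(\cC_e)$ denote the Hochschild homology sheaves on the coarse space of $\cC$. We claim that for $e\gg0$, the image in $HC_3^-(R)$ of a class in $HC_3^-(\cC_e)$ depends only on the section of $\mathcal H_3(\cC_e)$ which the class defines.

Let $\Spec T\subset X$ be an invariant affine open set, and let $T_e$ be the ring of the $e$th neighborhood of $C$ in it. Here $\mathcal H_j(\cC_e)$ is the invariant part of the sum over $g\in\{1,\inv\}$ of
\[
\operatorname{Tor}_j^{T_e\otimes T_e}(T_e,T_e^g),
\]
where the superscript twists the bimodule structure by $g$. By the Artin-Rees lemma, this inverse system is pro-isomorphic to $\operatorname{Tor}_j^{T\otimes T}(T,T^g)\otimes_TT_e$. Since $T$ is smooth of dimension three, the system is pro-zero for $j>3$.

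The group $HC_3^-(R)$ is finite dimensional, because $HP_3(R)=0$ and $HC_2(R)$ is finite dimensional. It is the inverse limit of the third homology groups of the truncations of the negative cyclic complex to finitely many columns, so it injects into one of them. Take the same truncation for $\cC_e$. The kernel of the map from its third homology to $H^0(\mathcal H_3(\cC_e))$ has a finite filtration by subquotients of the groups $H^i(\mathcal H_j(\cC_e))$ with $j>3$. This kernel is therefore pro-zero, which proves the claim.

\emph{Step 3: approximation.} Let $Y_e$ be the $e$th neighborhood of $p(\cC)$ in $\cS$. Since $\cS$ is affine over the curve $\cP$, the map $H^1(\cS,K_{\cS})\to H^1(Y_e,K_{\cS}|_{Y_e})$ is surjective. By GAGA there is $W'\in\CC[x^{\pm1},\lambda]$ such that $\cT_W$ and $\cT_{W'}$ are isomorphic as torsors over $Y_e$. This embeds $\cC_e$ in $\cT_{W'}$ over $\cS$.

An isomorphism of torsors is locally a translation. So the volume forms of $\cX$ and $\cT_{W'}$ restrict to the same K\"ahler $3$-form on $\cC_e$, and hence to the same section of $\mathcal H_3(\cC_e)$. For large $e$, Steps 1 and 2 give $\sigma\equiv c\,f_{W'}\rho$ modulo $J^2$.

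Take $e$ also so large that the universal sheaf over $\OO_{N_0}/\mathfrak m^{2l}$ is supported on $Y_e$. Since $\cT_{W-W'}$ is trivial over $Y_e$, this family has a $(W-W')$-lift. By \eqref{eqn: crit N}, the differential of $(f_W-f_{W'})\rho$ vanishes modulo $\mathfrak m^{2l}$. So this function is constant modulo $\mathfrak m^{2l}\subset J^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: MT}]
Rescaling $A$ trivializes the family of maps $N_t\to B_r$ over $t\in\CC^*$. Since $N$ is smooth over $\CC$, the nearby cycles of its constant sheaf are the constant sheaf on $N_0$. Nearby cycles commute with proper pushforward and with perverse cohomology. Hence $\Psi M_t=M_0$.

By Lemmas~\ref{lem: N} and \ref{lem: dcritical}, $(N_0,cf\rho)$ is a critical chart for $\M^\epsilon$ near the whole fiber over $\gamma'$. The orientation $K_{N_0}$ is Calabi-Yau, and for it $\phi^\bullet$ is the perverse sheaf of vanishing cycles of $f\rho$. Two Calabi-Yau orientations differ by the double cover of square roots of an invertible function. Such a function is locally constant on the compact fiber, so the cover is trivial near the fiber and the two sheaves agree there.

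Near the fiber, $\rho$ is the composition of $\pi^\epsilon$ with pushforward of cycles to $B_r$. The latter map is finite near $\gamma'$, because $\gamma'$ is isolated in its fiber by Proposition~\ref{prop: model}. Finite pushforward is perverse exact, so we may compute $\MT_\inv(\gamma')$ with $\rho$ in place of $\pi^\epsilon$. Writing $\phi_f$ for the perverse vanishing cycle functor, we have
\[
\pH^i\big(R\rho_*\,\phi_{f\rho}\,\QQ_{N_0}[\dim N_0]\big)=\phi_f\,\pH^i\big(R\rho_*\QQ_{N_0}[\dim N_0]\big).
\]
Taking Euler characteristics of stalks at $b_{\gamma'}$ and summing over $\rr$ gives the formula.
\end{proof}

\section{Reduction to the cone (PT theory)}\label{sec: PT}

\subsection{Overview}
We now prove the counterpart of Proposition~\ref{prop: MT}.

\begin{proposition}\label{prop: PT}
We have $Z_0=\Psi Z_t$, and for all $\gamma'\leq\gamma$
\[
Z^{\PT}_\inv(\gamma')=(\Phi_fZ_0)(b_{\gamma'}).
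\]
\end{proposition}

A stable pair on a non-reduced curve need not remain stable when pushed forward to $\cS$, so there is no evident smooth proper space to play the role of $N$. Instead we let the torsor vary. This produces a space which is proper over the cotangent bundle of the Hitchin base, and both identities can be read off from its Lagrangian cycle.

\subsection{Characteristic cycles}
The characteristic cycle $\Ch$ is an isomorphism from constructible functions on a complex manifold to conic Lagrangian cycles in its cotangent bundle. We normalize it so that the function $(-1)^{\dim Y}$ on a submanifold $Y$ goes to the conormal bundle. We use three standard facts.
\begin{enumerate}
\item[(a)] If $\rho:U\to B$ is proper on the support of $\alpha$, then $\Ch(\rho_*\alpha)$ is obtained from $\Ch(\alpha)$ by refined pullback and pushforward along $T^*U\leftarrow U\times_BT^*B\to T^*B$ \cite[Prop.~9.4.2]{KS}.
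\item[(b)] $\Ch(\Psi\alpha_t)=\lim_{t\to0}\Ch(\alpha_t)$ \cite{Sabbah,Ginzburg}.
\item[(c)] For a holomorphic function $G$ on a manifold $U$, the Behrend function of $\Crit(G)$ is $(-1)^{\dim U}\Phi_G(1)$. Its characteristic cycle is the limit as $c\to0$ of the graphs of $dG/c$, which is the normal cone of $\Crit(G)$ \cite{Behrend,PP}.
\end{enumerate}

In this subsection $B$ is any vector space, and $U$ is a smooth Deligne-Mumford stack of finite type with separated diagonal. Let $\rho:U\to B$ and $G:U\to\CC$ be morphisms. Let $V$ be an open substack of
\[
\{(u,\xi)\in U\times B^*:\ dG=\rho^*\xi\},
\]
and assume that $V$ is an algebraic space and that $\mu=(\rho,\xi):V\to T^*B$ is proper.

As the zero locus of a section of $T^*U$, the space $V$ carries a localized Euler class of dimension $\dim B$. The tautological $1$-form on $T^*B$ pulls back to $dG$, so $\mu(V)$ is isotropic and has dimension at most $\dim B$. The pushforward of the Euler class to $\mu(V)$ is therefore a well defined cycle $\Lambda$ in $T^*B$.

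For a holomorphic function $f$ on an open subset of $B$, let $V[f]$ be the preimage in $V$ of the graph of $df$. It is open in $\Crit(G-f\rho)$ and proper over the domain of $f$.

\begin{lemma}\label{lem: microlocal}
If $\Lambda$ is conic, then
\[
\Ch(\rho_*\nu_{V[0]})=\Lambda\qquad\text{and}\qquad\rho_*\nu_{V[f]}=\Phi_f\,\rho_*\nu_{V[0]} .
\]
\end{lemma}

\begin{proof}
We first prove that
\begin{equation}\label{eqn: limit}
\Ch(\rho_*\nu_{V[f]})=\lim_{c\to0}c^{-1}(\Lambda-df),
\end{equation}
where translation and scaling act on the fibers of $T^*B$.

Near a point $b\in B$, both sides depend only on the germ of $U$ along the compact fiber $V[f]_b$. This fiber is Hausdorff and has trivial stabilizers. Cover it by finitely many compact sets lying in \'etale charts of $U$, and glue the charts one at a time along small neighborhoods of the overlaps. After shrinking, the result is a Hausdorff manifold which is \'etale over $U$ and contains the fiber. So we may assume that $U$ is a manifold, after restricting $\mu$ to a neighborhood of $df(b)$.

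Let $\Gamma\subset T^*U\times\CC$ be the closure of the union of the graphs of $d(G-f\rho)/c$ for $c\neq0$. Its refined pullback to $U\times B^*\times\CC$ is supported where $dG=\rho^*(df+c\xi)$. Restrict this class to the open subset of its support on which $(u,df+c\xi)\in V$. That subset is closed in the base change of $\mu$ along $(b,\xi,c)\mapsto(b,df+c\xi)$, so it is proper over $T^*B\times\CC$. Push the class forward to its image.

The image has isotropic fibers over $\CC$. For $c\neq0$ this was noted above. For $c=0$ it holds because the tautological form vanishes on the conic Lagrangian $\Gamma_0$. So we obtain a cycle of dimension $\dim B+1$ with no component contained in a fiber. Gysin restriction to a value of $c$ commutes with refined pullback and proper pushforward. The fiber of our cycle over $c\neq0$ is therefore $c^{-1}(\Lambda-df)$, and by (a) and (c) its fiber over $0$ is $\Ch(\rho_*\nu_{V[f]})$. This proves \eqref{eqn: limit}. Taking $f=0$ gives the first assertion.

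Next we claim that every algebraically constructible function $\alpha$ on $B$ satisfies
\[
\Ch(\Phi_f\alpha)=\lim_{c\to0}c^{-1}(\Ch(\alpha)-df).
\]
Both sides are additive. By resolution of singularities, we may take $\alpha=(-1)^{\dim U'}\rho'_*1$ for a proper map $\rho':U'\to B$ from a smooth variety. The claim is then \eqref{eqn: limit} for $U'$ with $G=0$, by (a), (c), and the compatibility of $\Phi_f$ with $\rho'_*$. Applying the claim to $\alpha=\rho_*\nu_{V[0]}$ and comparing with \eqref{eqn: limit} gives the second assertion.
\end{proof}

\subsection{Varying the torsor}
Fix $\rr\neq0$ and $n$, and return to the stack $U$ of Section~\ref{subsec: critical}. We regard $B'$ as a vector space whose coordinates are the coefficients of the power sums $\sum_a\lambda_a(x)^i$ for $1\leq i\leq r$. Each $\xi\in B'^*$ is then $f_{W_\xi}$ for a unique linear combination $W_\xi$ of the monomials
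\begin{equation}\label{eqn: monomials}
x^{-m-1}\lambda^i,\qquad 1\leq i\leq r,\quad 0\leq m\leq(k+1)i .
\end{equation}

We must choose $\mathfrak B$ before $k$. In our trivializations $A=O(x)$ at infinity, and a section of $\cK$ is regular there when it is $O(x^{-3})$. So for a $W_\xi$-lift, \eqref{eqn: glue} shows that $\Theta_0$ has a pole of order at most $r+1$ at $\infty$, whatever $k$ is. If $s$ is a framing, the vectors $A^a\Theta_0^{a'}s$ with $a+a'<r$ span the generic fiber. So $E(e)$ is generically generated by global sections for some $e$ depending only on $r$. Hence $n$ is bounded below, and for fixed $n$ the bundles which occur form a bounded family independent of $k$. We choose $\mathfrak B$ to contain this family, and then choose $k$.

By Lemma~\ref{lem: critical}, the framed $W_\xi$-lifts for all $\xi$ and all residues $t$ form an open substack $V$ of $\{dG=\rho^*\xi\}\subset U\times B'^*$. Here differentials are taken along the fibers of $t$. Framed lifts have no automorphisms. So $V$ is an algebraic space of finite type, and we may replace $U$ by its open Deligne-Mumford locus.

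\begin{lemma}\label{lem: proper}
The map $(\rho,\xi,t):V\to T^*B'\times\CC$ is proper.
\end{lemma}

\begin{proof}
Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Suppose that $(b,\xi,t)$ is defined over $R$ and that a framed lift is given over the fraction field. Let $\OO_\zeta$ be the local ring of $\cP_R$ at the generic point of the special fiber. The operators $A$ and $\partial_\lambda W_\xi(x,A)$ are integral over $\OO_\zeta$.

We claim that $\Theta_0$ is integral too. If not, let $-a<0$ be the least valuation of an eigenvalue. After extending $R$ we may assume that $a$ is an integer. The characteristic polynomials of $\varpi^a\Theta_0$ and $\varpi^a\Theta_\infty$ then have regular coefficients on the charts $x\neq\infty$ and $x\neq0$ of $\cP_R$. They agree modulo $\varpi$, by \eqref{eqn: glue} and commutativity. So on the special fiber their non-leading coefficients glue to sections of positive powers of $\cK$, which must vanish. This contradicts the fact that $\varpi^a\Theta_0$ has an eigenvalue which is a unit.

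It follows that $\OO_\zeta[A,\Theta_0]\,s$ is a lattice. It is the only lattice preserved by $A$ and $\Theta_0$ whose reduction is generated by $s$. It extends $\cE$ over the complement of finitely many closed points of $\cP_R$. Since $\cP_R$ is regular of dimension two, the bundle and the sections $A,\Theta_0,\Theta_\infty,s$ extend uniquely across these points. The equations, including the residue condition, persist by flatness. So the framed lift has a unique extension over $R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: PT}]
We treat the coefficient given by $(\rr,n)$. We may work on $B'$, since $\Phi_f$ and $\Psi$ commute with extension by zero from $B_r$.

Let $\Lambda_t$ be the cycle attached to the fiber $V_t$ of $V$. It is conic, because scaling $\xi$ and the $\Theta_i$ together preserves $V_t$. We have $V_t[0]=P_t(\rr,n)$. So by Lemma~\ref{lem: microlocal}, $\Lambda_t$ is the characteristic cycle of our coefficient of $Z_t$. By Lemma~\ref{lem: proper}, the localized Euler class of $V$ pushes forward to a cycle on $T^*B'\times\CC$. Its support has isotropic fibers, and its Gysin restriction to each $t$ is $\Lambda_t$. Hence $\Lambda_0=\lim\Lambda_t$. Rescaling $A$ shows that $Z_t(b)$ is constructible in $(b,t)$ for $t\neq0$. Fact (b) now gives $Z_0=\Psi Z_t$.

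For the second identity we must identify $V_0[f]$. A point of $\Crit(G-f\rho)$ over $b$ is also a critical point of $G-\xi\rho$, where $\xi=df(b)$. It thus determines two solutions of \eqref{eqn: glue}, one for $W$ and one for $W_\xi$. We check that $s$ is a framing for both or for neither.

Near $\Sigma$, write $W_\lambda\equiv\sum_{i=1}^ra_i(x)\lambda^{i-1}$ modulo $b$. Then $df(b)$ is the contour integral of $\sum_ia_i/i$ against the variation of the $i$th power sum. So $\partial_\lambda W_\xi$ is obtained by keeping the terms $x^{-m-1}$ of $a_i$ in the range \eqref{eqn: monomials}. The remaining terms of $a_i$ form a function holomorphic on $\Delta_0$, plus a function holomorphic on $\Delta_\infty$ which is $O(x^{-(k+1)i-2})$. Multiplied by $A^{i-1}$, the latter vanishes on $k\infty$ as a section of $\cEnd(\cE)\otimes\cK$. By the uniqueness in Lemma~\ref{lem: critical}, the two operators $\Theta_0$ differ by a polynomial in $A$ with coefficients holomorphic in $x$. The two framing conditions therefore agree. The same modification turns any framed $W$-lift into a framed $W_\xi$-lift, so its bundle lies in $\mathfrak B$.

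Thus $V_0[f]$ is the space of all framed $W$-lifts with residue $0$ and invariants $(\rr,n)$. By Proposition~\ref{prop: model}, its germ along the fiber over $b_{\gamma'}$ is the germ of $\PT_{n,\epsilon}(X,\inv)$ along the fiber over $\gamma'$. The Behrend function depends only on the analytic germ, so Lemma~\ref{lem: microlocal} gives the second identity.
\end{proof}

\section{Proof of the correspondence}\label{sec: proof}

\begin{proof}[Proof of Theorem~\ref{thm: local}]
Apply $\Psi$ to Proposition~\ref{prop: smooth quadric}. By Lemma~\ref{lem: commute} and the first assertions of Propositions~\ref{prop: MT} and \ref{prop: PT},
\[
Z_0=\Psi Z_t=\E(\Psi M_t)=\E(M_0).
\]
Since $\Psi$ is unchanged by $t\mapsto-t$, we also get $M_0(y,w)=M_0(y,w^{-1})$.

Let $\gamma\neq0$ be admissible, and let $f=f_W$ come from Proposition~\ref{prop: model}. By Lemma~\ref{lem: commute},
\[
\Phi_fZ_0=\E(\Phi_fM_0).
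\]
Evaluate this at $b_\gamma$. The left side is $Z^{\PT}_\inv(\gamma)$ by Proposition~\ref{prop: PT}. The right side involves only the values of $\Phi_fM_0$ at the divisors $b_{\gamma'}$ of $b_\gamma$. By Proposition~\ref{prop: MT} these are the polynomials $\MT_\inv(\gamma')$, so the right side is $\E(\MT_\inv)(\gamma)$.

Proposition~\ref{prop: MT} also gives the statements about orientations, and it transfers the symmetry of $M_0$ to $\MT_\inv(\gamma)$. Finally, $\MT_\inv(\gamma)$ is a Laurent polynomial because $|\epsilon|\leq r/2$ with $r=H\cdot\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: global}]
The invariant cycles of class $\beta$ form a variety of finite type, and they and their invariant subcycles are admissible. The exponents of $y$ and $w$ in $\MT_\inv(\gamma)$ are bounded in terms of $r=H\cdot\beta$, since $|\epsilon|\leq r/2$ and $\dim N_0=2r_+r_-+1$. Solving $Z^{\PT}_\inv=\E(\MT_\inv)$ for $\MT_\inv$ by induction on degree shows that $\MT_\inv$ is constructible.

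Hence $\MT_\beta$ is a Laurent polynomial with integer coefficients. It is symmetric in $w$ by Theorem~\ref{thm: local}, and in $y$ by Verdier duality. So it is an integer polynomial in $\psi_y$ and $\psi_w$. The $n^{\MT}_{g,h}(\beta)$ are therefore integers, finitely many are non-zero, and these have $h\geq0$ and $g+1-2h\geq0$.

Euler integration over Chow varieties is compatible with exterior products, and with pushforward along addition and multiplication of cycles. Integrating the logarithm of $Z^{\PT}_\inv=\E(\MT_\inv)$ gives, in all admissible classes,
\[
\log Z^{\PT}(X,\inv)=\sum_{k>0}\sum_{\beta\neq0}\frac{Q^{k\beta}}{k}\cdot
\frac{\MT_\beta\big(-(-y)^k,w^k\big)}{\psi_{-(-y)^k}} .
\]
Substituting \eqref{eqn: nMT} and comparing with \eqref{eqn: nPT} by induction on degree, we conclude that $n^{\PT}_{g,h}(\beta)=n^{\MT}_{g,h}(\beta)$.
\end{proof}

\end{document}
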